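\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\title[Sharp Transversal Variation]{The Regularity and Neumann Problem under a Sharp Condition on the Transversal Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $n\geq1$, let $\phi\colon\R^n\to\R$ be Lipschitz and let $\Omega=\{X=(x,t)\,|\,t>\phi(x)\}$. Our subject is the Dirichlet problem
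\begin{equation}\label{dirichlet}
Lu=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,
\end{equation}
together with the Neumann problem
\begin{equation}\label{neumann}
Lu=0\ \text{ in }\Omega,\qquad \nu\cdot A\nabla u\,d\sigma=g\,dx\ \text{ on }\partial\Omega .
\end{equation}
Here $L=\dv A\nabla$, $\nu$ is the outward normal, $\sigma$ is surface measure, and $\partial\Omega$ is parametrised by $x\in\R^n$. The matrix $A$ is real and Borel measurable, it need not be symmetric, and at every point
\begin{equation}\label{ellipticity}
\lambda|\xi|^2\leq A\xi\cdot\xi,\qquad |A|\leq\Lambda ,
\end{equation}
where $\lambda>0$ and $|A|$ is the Hilbert--Schmidt norm. We take $f,g\in C_0^\infty(\R^n)$ with $\int g=0$. By the solution of either problem we mean the weak solution with $\nabla u\in L^2(\Omega)$ given by the Lax--Milgram Theorem. We write $N$ for the non-tangential maximal function, and $\widetilde N$ for its variant in which the value at $X$ is replaced by the $L^2$ mean over the ball with centre $X$ and radius $\dist(X,\partial\Omega)/2$.

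\begin{definition}
Let $1<p<\infty$.

(i) $(D)_p^A$ holds if $\|N(u)\|_p\leq C\|f\|_p$ for the solutions of (\ref{dirichlet}).

(ii) $(N)_p^A$ holds if $\|\widetilde N(\nabla u)\|_p\leq C\|g\|_p$ for the solutions of (\ref{neumann}).

(iii) $(R)_p^A$ holds if $\|\widetilde N(\nabla u)\|_p\leq C\|\nabla f\|_p$ for the solutions of (\ref{dirichlet}).
\end{definition}

These estimates extend by density to the data used in \cite{KR}. There Kenig and Rule proved $(N)_p$ and $(R)_p$ for some $p>1$ when $n=1$ and $A$ is constant on vertical lines. We will determine how much $A$ may vary along these lines, measuring the variation by counting jumps. Put $A_\phi(x,t)=A(x,\phi(x)+t)$ for $t>0$.

\begin{definition}\label{jumps}
Let $M$ be a matrix-valued Borel function on $\R^{n+1}_+$. We denote by $J_\eps(x,r)$ the supremum of the integers $k\geq 0$ for which there are heights $0<s_i<t_i\leq r$ with $2t_i\leq s_{i+1}$, and points $y_i$, such that
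\[
|M(y_i,s_i)-M(y_i,t_i)|>\eps\qquad(1\leq i\leq k).
\]
If $n=1$ we require $y_i=x$, and if $n\geq2$ we require $|y_i-x|<s_i$. We set
\[
\cN_M(\eps)=\sup_Q\fint_QJ_\eps(x,\ell(Q))\,dx,
\]
where $Q$ runs over the cubes in $\R^n$ and $\ell(Q)$ is the side length.
\end{definition}

The sets $\{J_\eps(\cdot,r)\geq k\}$ are projections of Borel sets, so they are Lebesgue measurable. If $M$ is independent of $t$, then $\cN_M=0$. We can now state our main result.

\begin{theorem}\label{main}
Let $n\geq1$ and let $A$ satisfy (\ref{ellipticity}). Suppose that $A_\phi=A_1+A_2$, where $A_1$ and $A_2$ are real, bounded and Borel,
\begin{equation}\label{entropy}
\int_0^\infty\sqrt{\cN_{A_1}(\eps)}\,d\eps<\infty,
\end{equation}
and
\begin{equation}\label{dkp}
\Big(\osc_{B_{t/2}(x,t)}A_2\Big)^2\,\frac{dx\,dt}{t}\quad\text{is a Carleson measure.}
\end{equation}
Then there is a $p_0>1$ such that $(D)^{A^t}_{p'}$ and $(R)^A_p$ hold for $1<p<p_0$, and so does $(N)_p^A$ if $n=1$. Moreover, $(R)_p^A$ holds for every $p$ for which $(D)_{p'}^{A^t}$ holds.
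\end{theorem}

Here $A^t$ is the transpose and $1/p+1/p'=1$. No smallness is assumed, and the case $A_2=0$ is the main one. The integral in (\ref{entropy}) is the exact threshold.

\begin{theorem}\label{sharp}
Let $\cN\colon(0,\infty)\to[0,\infty)$ be any non-increasing function with $\int_0^1\sqrt{\cN}=\infty$. For each $n\geq1$ there is a smooth symmetric matrix $A$ on $\R^{n+1}_+$ which satisfies (\ref{ellipticity}) and
\[
J_\eps(x,r)\leq\cN(\eps)+1/\eps\qquad\text{for all $x$, $r$ and $\eps$,}
\]
but whose elliptic measure is singular with respect to Lebesgue measure. For every $p$, both $(D)_p$ and $(R)_p$ fail, and so does $(N)_p$ if $n=1$. For a suitable $\cN$, the path $t\mapsto A(\cdot,t)$ has finite $2$-variation in $L^\infty(\R^n)$.
\end{theorem}

The term $1/\eps$ has no effect on the convergence of the integral at zero. Now let $V_\rho(x,r)$ be the supremum of $\sum_i|A_\phi(y_i,s_i)-A_\phi(y_i,t_i)|^\rho$ over non-overlapping intervals $[s_i,t_i]\subset(0,r]$ and points $y_i$ as in Definition \ref{jumps}. When $n=1$ this is the usual $\rho$-variation sum along a vertical segment. Since $\eps^\rho J_\eps\leq V_\rho$, the two theorems give the following.

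\begin{corollary}\label{variation}
Let $1\leq\rho<\infty$. The condition $\sup_Q\fint_QV_\rho(x,\ell(Q))\,dx<\infty$ implies the conclusions of Theorem \ref{main} if and only if $\rho<2$.
\end{corollary}

For instance, in the plane $(N)_p$ and $(R)_p$ hold for some $p>1$ as soon as each entry of $A$ is monotone on each vertical line.

For $t$-independent coefficients, the Dirichlet problem was solved by Kenig, Koch, Pipher and Toro \cite{KKPT} when $n=1$. The Dirichlet and regularity problems were solved in all dimensions by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP1,HKMP2}. The case $A_1=0$ of Theorem \ref{main} is found in \cite{KP3,DPP} for the Dirichlet problem, in \cite{DHP,MPT,F} for the regularity problem, and in \cite{DHP} for the planar Neumann problem. Perturbations of the kind studied in \cite{FJK,FKP,KP2} can also be placed in $A_2$.

The closest earlier work is Ulmer's. He treats the Dirichlet and regularity problems when $\int_0^\infty\|\partial_tA\|_\infty\,dt<\infty$ and $t|\partial_tA|\leq C$ \cite{U1,U3}. In the plane he solves the Dirichlet problem when $\sup_{B_{t/2}(x,t)}|\partial_tA|\,dx\,dt$ is a Carleson measure \cite{U1,U2}, and \cite{U4} concerns the passage from the Dirichlet to the regularity problem under such a condition. These hypotheses imply that of Corollary \ref{variation} with $\rho=1$. Thus we obtain solvability under the $L^1$ Carleson condition in every dimension, and we extend it to the whole admissible range of $\rho$. In the plane we also remove the supremum over balls.

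Two restrictions in Theorem \ref{main} are necessary even for $t$-independent matrices. No single $p$ serves all operators \cite[Appendix]{KR}, and Mourgoglou \cite{M} has recently shown that $(N)_p$ may fail for every $p$ when $n\geq2$. We make no claim about counting jumps on single lines when $n\geq2$.

Section \ref{prelim} collects notation and standard facts. In Section \ref{reduct} we reduce Theorem \ref{main} to the existence of correctors, in the sense of homogenisation, whose errors satisfy a Carleson condition. We use the oscillating test functions of Murat and Tartar \cite{MT}. The comparison of the Green function with constant coefficient solutions is in the spirit of \cite{DLM,BTZ}, and periodic homogenisation was applied to elliptic measure in \cite{DGMQ}. In Section \ref{plane} we construct the correctors in the plane from L\'epingle's inequality, and in Section \ref{higher} we construct them for $n\geq2$ from the Kato square root estimate. Both constructions use chaining, as in Dudley's entropy bound. Theorem \ref{sharp} is proved in the Appendix.

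The constants $C,c>0$ may change between occurrences. They depend only on $n$, $\lambda$, $\Lambda$, $\|\nabla\phi\|_\infty$, the exponent in use and the bounds in the hypotheses.

\section{Preliminaries}\label{prelim}

The map $(x,t)\mapsto(x,t-\phi(x))$ has a Jacobian matrix $P=P(x)$ of determinant one. It transforms our problems into those on $\R^{n+1}_+$ for the matrix $PA_\phi P^t$, which we call $A$ from now on. We adjust $\lambda$ and $\Lambda$ so that (\ref{ellipticity}) holds for both $A$ and $A_\phi$. Double integrals are over $\R^{n+1}_+$, $\Delta(x,r)$ is a ball in $\R^n$, and $T(x,r)=\Delta(x,r)\times(0,r)$. For a function $\psi$ on $\R^n$ we put $\psi_r=r^{-n}\psi(\cdot/r)$.

The letters $Q$, $R$ and $S$ will denote dyadic cubes in $\R^n$. We write $\ell=\ell(Q)$ and
\[
\tau_Q=4\sqrt n\,\ell,\qquad W_Q^0=Q\times[\tau_Q,2\tau_Q),\qquad W_Q=3Q\times(\tau_Q/2,4\tau_Q),
\]
with $3Q$ open. Thus $|x-y|<\tau_Q/2$ for $x\in Q$ and $y\in3Q$. We call $Q$ and $Q'$ \emph{neighbours} if $W_Q\cap W_{Q'}\neq\emptyset$; the intersection is then a box with sides comparable to $\ell$. We use the scale-invariant norms
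\begin{gather*}
\av{h}_Q=\Big(\fint_{W_Q}|h|^2\Big)^{1/2},\qquad [h]_Q=\sup_{W_Q}\sum_{k=0}^2\ell^k|\nabla^kh|,\\
\av{h}_{-1,Q}=\sup\Big\{\Big|\fint_{W_Q}h\varphi\Big|\ :\ \varphi\in C_0^\infty(W_Q),\ \ell\av{\nabla\varphi}_Q\leq1\Big\}.
\end{gather*}
Note that $\av{h}_{-1,Q}+\ell\av{\nabla h}_{-1,Q}\leq C\av{h}_Q$. Fix a partition of unity $0\leq\eta_Q\in C_0^\infty(W_Q)$ with $[\eta_Q]_Q\leq C$.

We say that $\beta_Q\geq0$ is a \emph{Carleson sequence} if $\sum_{Q\subset R}\beta_Q^2|Q|\leq C|R|$ for all $R$. Such a sequence is bounded, and its sums over neighbours form another one. The tent space inequality of \cite{CMS}, in dyadic form, gives
\begin{equation}\label{tent}
\sum_Q\beta_Qc_Q|Q|\leq C\int_{\R^n}\Big(\sum_{Q\ni x}c_Q^2\Big)^{1/2}dx\qquad(c_Q\geq0).
\end{equation}

The next lemma lists standard properties of the Green function and elliptic measure with pole at infinity. They hold for every real matrix satisfying (\ref{ellipticity}); see \cite{K}, \cite{KKPT} and \cite{BTZ}.

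\begin{lemma}\label{green}
(i) There is a positive solution of $LU=0$, unique up to a constant factor, which vanishes continuously on the boundary. It satisfies
\[
\sup_{T(x,r)}U+r\Big(\fint_{T(x,r)}|\nabla U|^2\Big)^{1/2}\leq CU(x,r)
\]
and the corresponding scale-invariant H\"older estimate.

(ii) There is a doubling measure $\omega$ on $\R^n$ with $U(x,r)\simeq r^{1-n}\omega(\Delta(x,r))$ and
\begin{equation}\label{riesz}
\int\psi\,d\omega=-\iint A\nabla U\cdot\nabla\psi\qquad(\psi\in C_0^\infty(\R^{n+1})).
\end{equation}

(iii) The elliptic measures $\omega^X$ of $L^t=\dv A^t\nabla$ have the same null sets as $\omega$. For $X\in W_Q$ and $a\geq0$ we have $\omega^X(Q)\geq c$ and $\int a\,d\omega^X\leq C\inf_Q\cM_\omega a$, where $\cM_\omega$ is the uncentred maximal operator of $\omega$.

(iv) $(D)_{p'}^{A^t}$ holds if and only if $\omega$ has a density satisfying the reverse H\"older inequality with exponent $p$. In that case $\omega\in A_\infty$ and $\cM_\omega$ is bounded on $L^{p'}(dx)$.
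\end{lemma}

Except in the Appendix, $J_\eps$ and $\cN$ refer to $A_1$. By enclosing $3R$ in a larger cube we see that
\begin{equation}\label{count}
\int_{3R}J_\eps(x,4\tau_R)\,dx\leq C\cN(\eps)|R|.
\end{equation}
Put $M_Q(x)=A_1(x,\tau_Q)$ and let $z_Q$ be the value of $A_2$ at the centre of $W_Q$.

\begin{lemma}\label{freeze}
Let $o_Q=\sup_{W_Q}|A_2-z_Q|$. Let $d_Q=\av{A_1-M_Q}_Q$ if $n=1$, and $d_Q=\sup_{W_Q}|A_1-M_Q|$ if $n\geq2$. Under the hypotheses of Theorem \ref{main}, $o_Q$ and $d_Q$ are Carleson sequences.
\end{lemma}

\begin{proof}
For $o_Q$ this follows from (\ref{dkp}) by covering $W_Q$ with boundedly many small balls. Boxes four generations apart have heights separated by a factor of two. So, if $n\geq2$, at most $4J_\eps(x,4\tau_R)$ cubes with $x\in Q\subset R$ have $d_Q>\eps$. If $n=1$, the same number bounds the generations of $Q\subset R$ for which $|A_1(x,t)-M_Q(x)|>\eps$ for some $t\in(\tau_Q/2,4\tau_Q)$. In both cases (\ref{count}) gives
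\[
\sum_{Q\subset R}d_Q^2|Q|\leq C|R|\int_0^\infty\eps\cN(\eps)\,d\eps .
\]
The integral is finite by (\ref{entropy}), because $\eps\sqrt{\cN(\eps)}\leq\int_0^\eps\sqrt\cN$.
\end{proof}

\section{Reduction to the existence of correctors}\label{reduct}

In this section $A$ is any real matrix on $\R^{n+1}_+$ satisfying (\ref{ellipticity}).

\begin{definition}\label{correctors}
We say that $A$ has correctors if there are a constant $C$ and a Carleson sequence $\beta_Q$ with the following property. For each $Q$ and each coordinate vector $e\in\R^{n+1}$ there are a real $\chi\in W^{1,2}(W_Q)$ and a constant vector $\bar F$ such that $\av{\nabla\chi}_Q\leq C$ and, with $F=A(e+\nabla\chi)$,
\begin{equation}\label{corr}
\ell^{-1}\av{\chi}_Q+\ell\av{\dv F}_{-1,Q}+\av{F-\bar F}_{-1,Q}\leq\beta_Q .
\end{equation}
\end{definition}

These bounds imply $|\bar F|\leq C$. We will prove the following.

\begin{theorem}\label{abstract}
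If $A$ and $A^t$ have correctors, then $(D)_q^{A^t}$ holds for all large $q$, and $(R)_p^A$ holds whenever $(D)_{p'}^{A^t}$ does.
\end{theorem}

The proof has three steps. We first replace $A$, in a weak sense, by a smooth matrix. We then show that $\omega\in A_\infty$, and finally we prove $(R)_p$ by duality. The hypothesis of Theorem \ref{abstract} is in force throughout.

\begin{lemma}\label{homog}
There are a smooth uniformly elliptic matrix $A_0$ and a Carleson sequence $\beta_Q$ such that $[A_0]_Q\leq C$, $\ell|\nabla A_0|\leq\beta_Q$ on $W_Q$, and
\begin{equation}\label{weak}
\Big|\iint(A-A_0)\nabla u\cdot\Psi\Big|\leq C\sum_Q|W_Q|\big(\beta_Q\av{\nabla u}_Q+\ell\av{Lu}_{-1,Q}\big)[\Psi]_Q
\end{equation}
for all $u\in W^{1,2}_{\rm loc}$ and all smooth vector fields $\Psi$ for which $|\nabla u||\Psi|$ is integrable.
\end{lemma}

\begin{proof}
Take one sequence $\beta_Q$ for both $A$ and $A^t$. Fix $Q$ and rescale so that $\ell=1$. Let $\chi^*$, $F^*$ and $\bar F^*$ be given by Definition \ref{correctors} for $A^t$ and $e$, and define a constant matrix $A_Q$ by $A_Q^te=\bar F^*$ for each $e$. Then
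\[
(A-A_Q)\nabla u\cdot e=\nabla u\cdot(F^*-\bar F^*)-A\nabla u\cdot\nabla\chi^* .
\]
Let $D\subset W_Q$ be a box with sides comparable to $1$, let $u\in W^{1,2}(D)$ have mean zero, and let $\psi\in C_0^\infty(D)$. Multiplying by $\psi$ and integrating, we find
\begin{align*}
\int\psi(A-A_Q)\nabla u\cdot e={}&\int F^*\cdot\nabla(u\psi)-\int(F^*-\bar F^*)\cdot u\nabla\psi\\
&-\int A\nabla u\cdot\nabla(\chi^*\psi)+\int\chi^*A\nabla u\cdot\nabla\psi .
\end{align*}
By (\ref{corr}) and Poincar\'e's inequality,
\begin{equation}\label{local}
\Big|\int\psi(A-A_Q)\nabla u\Big|\leq C\big(\beta_Q\|\nabla u\|_{L^2(D)}+\|Lu\|_{W^{-1,2}(D)}\big)\|\psi\|_{C^2},
\end{equation}
and here the mean of $u$ no longer matters.

For a unit vector $\xi$, let $u=\xi\cdot X+\chi$, where $\chi$ is the corresponding linear combination of the correctors of $A$ on $W_Q$. Let $Q'$ be a neighbour of $Q$, let $D=W_Q\cap W_{Q'}$, and choose $\psi\geq0$ with $\int\psi=1$ and $\|\psi\|_{C^2}\leq C$. Then $\int\psi\nabla u=\xi+O(\beta_Q)$. By (\ref{local}) for $Q$ and for $Q'$, both $A_Q\xi$ and $A_{Q'}\xi$ are within $C(\beta_Q+\beta_{Q'})$ of $\int\psi A\nabla u$. Hence
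\begin{equation}\label{neigh}
|A_Q-A_{Q'}|\leq C(\beta_Q+\beta_{Q'}).
\end{equation}
Also,
\begin{align*}
\lambda\Big|\int\psi\nabla u\Big|^2&\leq\int\psi A\nabla u\cdot\nabla u\\
&=\int\psi A\nabla u\cdot\xi+\int A\nabla u\cdot(\nabla(\psi\chi)-\chi\nabla\psi)=A_Q\xi\cdot\xi+O(\beta_Q).
\end{align*}
So $A_Q\xi\cdot\xi\geq\lambda/2$ if $\beta_Q\leq c$. When $\beta_Q>c$ we redefine $A_Q=I$, which preserves (\ref{local}) and (\ref{neigh}).

Set $A_0=\sum\eta_QA_Q$. Since $A-A_0=\sum\eta_Q(A-A_Q)$, summing (\ref{local}) gives (\ref{weak}). The bound on $\nabla A_0$ follows from (\ref{neigh}) once $\beta_Q$ is replaced by a multiple of its sum over neighbours.
\end{proof}

\begin{lemma}\label{ainfty}
The measure $\omega$ has a density which satisfies a reverse H\"older inequality.
\end{lemma}

\begin{proof}
Let $\beta$ be the function equal to $\beta_Q$ on $W_Q^0$, and put
\[
\gamma(x,r)=\Big(\fint_{T(x,r)}\beta^2\Big)^{1/2},\qquad\gamma^*(x,r)=\sum_{j\geq0}2^{-j}\gamma(x,2^jr).
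\]
By Fubini's Theorem $\gamma^2\,dx\,dr/r$ is a Carleson measure. As $\gamma$ is bounded, the Carleson norm of $\gamma(x,2^jr)^2\,dx\,dr/r$ is at most $C(1+j)$. Let $G$ be the heat kernel at time one and let $m(x,r)=G_r*\omega(x)$. By doubling, $m(x,r)\simeq U(x,r)/r$, and $|\psi_r*\omega|\leq Cm(\cdot,r)$ for $\psi$ in a bounded subset of the Schwartz class. We will show that
\begin{equation}\label{logm}
r|\nabla_x\log m(x,r)|\leq C\sum_{j\geq0}(3/4)^j\gamma(x,2^jr).
\end{equation}

Translate, dilate and normalise so that $(x,r)=(0,1)$ and $U(0,1)=1$. Let $T_j=T(0,2^j)$ and let $\bar A$ be the mean of $A_0$ over $T_0$. Lemma \ref{green} gives $\|\nabla U\|_{L^2(T_j)}\leq C2^{Cj}$. The weighted Poincar\'e inequality $\|h-\fint_{T_j} h\|_{L^2(T_j)}\leq C\|t\nabla h\|_{L^2(T_j)}$ of \cite{BS} gives $\|A_0-\bar A\|_{L^2(T_j)}\leq C2^{Cj}\gamma(0,2^j)$. Group the boxes $W_Q$ according to the least $j\geq0$ with $W_Q\subset T_j$. On such a box $1+|X|\geq c2^j$. So (\ref{weak}) and the Cauchy--Schwarz inequality yield, for a fixed large $K$,
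\begin{equation}\label{const}
\Big|\iint(A-\bar A)\nabla U\cdot\nabla\psi\Big|\leq C\gamma^*(0,1)\sup_X\,(1+|X|)^K\sum_{k\leq3}|\nabla^k\psi(X)| .
\end{equation}
We draw two consequences. The first is that
\begin{equation}\label{wavelet}
|\psi_r*\omega(x)|\leq C\gamma^*(x,r)\,m(x,r)
\end{equation}
if $\psi$ lies in a bounded subset of the Schwartz class and $\hat\psi(\xi)=0$ for $|\xi|\leq1/2$. Indeed, extend $\psi(-\,\cdot)$ to a solution of $\dv\bar A^t\nabla\tilde\psi=0$ by multiplying its Fourier transform by $e^{-t\zeta(\xi)}$, where $\zeta$ is smooth away from the origin, homogeneous of degree one, and $\operatorname{Re}\zeta\geq c|\xi|$. The extension decays rapidly with all its derivatives. Since $U$ has zero trace and polynomial growth, $\iint\bar A\nabla U\cdot\nabla\tilde\psi=0$ and (\ref{riesz}) applies to $\tilde\psi$. Thus (\ref{const}) gives (\ref{wavelet}).

The second is that there is an $\eps_0>0$ such that
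\begin{equation}\label{growth}
\gamma^*(x,r)<\eps_0\quad\Longrightarrow\quad m(x,2r)\leq\tfrac32m(x,r).
\end{equation}
If not, there is a sequence of normalised counterexamples, with the same constants, for which $\gamma_k^*(0,1)\to0$. Along a subsequence $\bar A_k\to\bar A$, and on each $T_j$ we have $U_k\to U_\infty$ uniformly and weakly in $W^{1,2}$. By (\ref{riesz}) and (\ref{const}),
\[
\int\psi\,d\omega_k\to-\iint\bar A\nabla U_\infty\cdot\nabla\psi\qquad(\psi\in C_0^\infty(\R^{n+1})).
\]
So $U_\infty$ is a non-negative solution of a constant coefficient equation which vanishes on the boundary, with $U_\infty(0,1)=1$. Hence $U_\infty=t$, and $\omega_k$ converges weakly to a positive multiple of Lebesgue measure. Uniform doubling controls the Gaussian tails, so $m_k(0,2)/m_k(0,1)\to1$. This is a contradiction.

Since $\widehat{\nabla G}$ vanishes at the origin, a smooth dyadic partition of $\{|\xi|\leq1\}$ gives, for each $k\geq0$,
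\[
\nabla G=\sum_{j=0}^k2^{-j}(\psi^j)_{2^j}+2^{-k}(\varphi^k)_{2^k}.
\]
Here the $\psi^j$ and $\varphi^k$ are bounded in the Schwartz class, and $\widehat{\psi^j}=0$ on $\{|\xi|\leq1/2\}$. By (\ref{wavelet}),
\[
r|\nabla_xm(x,r)|\leq C\sum_{j=0}^k2^{-j}\gamma^*(x,2^jr)\,m(x,2^jr)+C2^{-k}m(x,2^kr).
\]
Take the least $k$ with $\gamma^*(x,2^kr)\geq\eps_0$, or let $k\to\infty$ if there is none. By (\ref{growth}), $m(x,2^jr)\leq(3/2)^jm(x,r)$ for $j\leq k$. This proves (\ref{logm}).

Thus $r|\nabla_x\log m|$ is bounded and $r|\nabla_x\log m|^2\,dx\,dr$ is a Carleson measure. This is the $A_\infty$ criterion of \cite{FKP}, whose proof we recall. Let $I$ be any cube of side $s\geq\delta>0$. Integrate the identity
\[
\partial_r\log m=2r\big(\dv_x\nabla_x\log m+|\nabla_x\log m|^2\big)
\]
over $I\times(\delta,s)$, using the divergence theorem on the first term. We obtain $\fint_I\log m(\cdot,s)\leq C+\fint_I\log m(\cdot,\delta)$. By doubling,
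\[
\fint_Im(\cdot,\delta)\leq C\inf_Im(\cdot,s)\leq C\exp\fint_I\log m(\cdot,\delta).
\]
On cubes of side less than $\delta$ the function $m(\cdot,\delta)$ is comparable to a constant. So the weights $m(\cdot,\delta)$ are in $A_\infty$ uniformly in $\delta$, and they satisfy a uniform reverse H\"older inequality \cite[\S7.3]{G}. We conclude by letting $\delta\to0$.
\end{proof}

The next lemma is a version of an estimate of Kenig and Pipher \cite{KP2}; see also \cite{F}. We prove it in the form we need.

\begin{lemma}\label{poisson}
Suppose that $(D)_q^{A^t}$ holds. Let $a_Q\geq0$ be non-zero for finitely many $Q$, let $a=\sum a_Q1_Q$, and let $|g|\leq\sum a_Q\ell^{-2}1_{W_Q}$. Let $v$ be the solution of $-L^tv=g$ with finite energy and zero trace. Then
\[
\mathcal S=\Big(\sum_Q\ell^2\av{\nabla v}_Q^21_Q\Big)^{1/2}\quad\text{satisfies}\quad\|\mathcal S\|_q\leq C\|a\|_q .
\]
\end{lemma}

\begin{proof}
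The solution with source $\ell^{-2}1_{W_Q}$ is at most $C$ near $W_Q$, by the energy estimate, Hardy's inequality and Moser's estimate. By the maximum principle it is at most $C\omega^X(Q)$ everywhere. Hence $|v(X)|\leq C\int a\,d\omega^X$. With $H=\cM_\omega a$, Lemma \ref{green} and Caccioppoli's inequality give
\begin{equation}\label{vbound}
\sup_{W_Q}|v|+\ell\av{\nabla v}_Q\leq C\inf_QH .
\end{equation}

Fix $R$ and $\mu>0$, and let $\vartheta(s)=(\mu^2+s^2)^{1/2}-\mu$. Let $\eta$ be a cut-off function equal to one on all $W_Q$ with $Q\subset R$, supported within $C\ell(R)$ of $R$, with $|\nabla\eta|\leq C/\ell(R)$. Test the equation for $v$ with $\vartheta'(v)U\eta$, test $LU=0$ with $\vartheta(v)\eta$, and subtract. This gives
\[
\lambda\iint\vartheta''(v)|\nabla v|^2U\eta\leq\iint|g|U\eta+C\iint(|v||\nabla U|+U|\nabla v|)|\nabla\eta| .
\]
We have $U\simeq\ell^{1-n}\omega(Q)$ on $W_Q$ and $\av{\nabla U}_Q\leq C\ell^{-n}\omega(Q)$. By (\ref{vbound}), the right-hand side is at most
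\[
C\sum_{Q\subset CR}\Big(a_Q+\frac{\ell(Q)}{\ell(R)}\inf_QH\Big)\omega(Q)\leq C\int_{CR}H\,d\omega .
\]
Let $Z_\mu=\{\cM_\omega H\leq\mu\}$, and let $\mathcal S_R$ be defined like $\mathcal S$ using only the cubes $Q\subset R$. If $Q$ meets $Z_\mu$, then $|v|\leq C\mu$ and so $\vartheta''(v)\geq c/\mu$ on $W_Q$. Therefore
\[
\int_{R\cap Z_\mu}\mathcal S_R^2\,d\omega\leq C\mu^2\omega(R).
\]

Restrict the sum in $\mathcal S$ to finitely many cubes. The set $\{\mathcal S>s\}$ is the disjoint union of the maximal cubes $R$ for which the terms with $Q\supset R$ add up to more than $s^2$. On such a cube, $\mathcal S>2s$ implies $\mathcal S_R>s$. Taking $\mu=\delta s$ and using $\omega\in A_\infty$, we get
\[
|\{\mathcal S>2s\}\cap Z_{\delta s}|\leq C\delta^c\,|\{\mathcal S>s\}| .
\]
For small $\delta$ this good-$\lambda$ inequality gives $\|\mathcal S\|_q\leq C\|\cM_\omega\cM_\omega a\|_q\leq C\|a\|_q$.
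\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
The first assertion follows from Lemmata \ref{ainfty} and \ref{green}. Suppose that $(D)_{p'}^{A^t}$ holds, and let $u$ solve (\ref{dirichlet}). Let $\Phi(\cdot,t)=\varphi_t*f$, where $\varphi\in C_0^\infty$ and $\int\varphi=1$. Then $E=\nabla\Phi$ has the form $K_t*\nabla f$ with $K\in C_0^\infty$, and $|E|+t|\nabla E|\in L^2(\R^{n+1}_+)$. Writing $\cM$ for the Hardy--Littlewood maximal operator and using Littlewood--Paley theory, we have
\begin{equation}\label{LP}
[E]_Q\leq C\inf_{Q'}\cM(\nabla f),\qquad\Big\|\Big(\sum_Q\ell^2\av{\nabla E}_Q^21_Q\Big)^{1/2}\Big\|_p\leq C\|\nabla f\|_p ,
\end{equation}
where $Q'$ is any neighbour of $Q$. Let $w=u-\Phi$, and apply Lemma \ref{poisson} with $q=p'$ and $g=\operatorname{sgn}(w)\sum a_Q\ell^{-2}1_{W_Q}$. With $B=A^t$ we have
\[
\iint gw=\iint B\nabla v\cdot\nabla w=-\iint B\nabla v\cdot E .
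\]

We treat the last integral as in Dahlberg's bilinear estimate \cite{D}. Let $B_0$ and $\beta_Q$ be given by Lemma \ref{homog} for $B$. Let $e=e_{n+1}$ and put
\[
\psi=\frac{B_0e\cdot E}{B_0e\cdot e},\qquad\Psi=E-\psi e,\qquad Z=B_0^t\Psi .
\]
The last component of $Z$ is zero. Writing $1=\partial_tt$ and integrating by parts in $t$ and then in $x$, we get
\[
\iint\nabla v\cdot Z=\iint t\,(\partial_tv\,\dv_xZ-\nabla v\cdot\partial_tZ).
\]
This is clear for $v\in C_0^\infty(\R^{n+1}_+)$ and extends by density, as $|Z|+t|\nabla Z|\in L^2$. Also $\psi e=\nabla(t\psi)-t\nabla\psi$, and $t\psi$ has finite energy and zero trace. Hence
\begin{align*}
\iint B\nabla v\cdot E={}&\iint tg\psi-\iint tB\nabla v\cdot\nabla\psi+\iint(B-B_0)\nabla v\cdot\Psi\\
&+\iint t\,(\partial_tv\,\dv_xZ-\nabla v\cdot\partial_tZ).
\end{align*}
On $W_Q$ we have $t|\nabla\psi|+t|\nabla Z|\leq C(\ell|\nabla E|+\beta_Q|E|)$, and $[\Psi]_Q\leq C[E]_Q$. So (\ref{weak}), (\ref{tent}), (\ref{LP}) and Lemma \ref{poisson} give
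\begin{align*}
\iint gw&\leq C\int a\,\cM(\nabla f)+C\sum_Q|Q|\,\ell\av{\nabla v}_Q\big(\ell\av{\nabla E}_Q+\beta_Q[E]_Q\big)\\
&\leq C(\|a\|_{p'}+\|\mathcal S\|_{p'})\|\nabla f\|_p\leq C\|a\|_{p'}\|\nabla f\|_p .
\end{align*}

The left-hand side is comparable to $\sum a_Qb_Q|Q|$, where $b_Q=\ell^{-1}\fint_{W_Q}|w|$. For a finite family of cubes, write $\sup_Qb_Q1_Q=\sum b_Q1_{Y_Q}$ with disjoint sets $Y_Q\subset Q$. Given $0\leq h\in L^{p'}$, choose $a_Q=|Q|^{-1}\int_{Y_Q}h$. Then $\int ak\leq\int h\,\cM k$ for every $k\geq0$, so $\|a\|_{p'}\leq C\|h\|_{p'}$. By duality and monotone convergence, $\|\sup_Qb_Q1_Q\|_p\leq C\|\nabla f\|_p$.

Finally, the estimates of Caccioppoli and Moser for $u-\fint_{W_Q}\Phi$ give
\[
\Big(\fint_{W_Q^0}|\nabla u|^2\Big)^{1/2}\leq C(b_Q+[E]_Q).
\]
After the usual change of aperture, this proves $(R)_p^A$.
\end{proof}

When $n=1$ we pass to the Neumann problem by conjugation, as in \cite{KR}. If $u$ solves (\ref{neumann}), define $\tilde u$ by $\nabla\tilde u=(-(A\nabla u)_2,(A\nabla u)_1)$. Then $|\nabla\tilde u|\simeq|\nabla u|$, the trace of $\tilde u$ has derivative $g$, and $\dv\widetilde A\nabla\tilde u=0$ with $\widetilde A=A^t/\det A$. Our data $g$ are exactly the derivatives of our data $f$, so
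\begin{equation}\label{conj}
(N)_p^A\quad\Longleftrightarrow\quad(R)_p^{\widetilde A}.
\end{equation}
To prove Theorem \ref{main} it remains to find correctors for $A$ and $A^t$ and, when $n=1$, for $\widetilde A$ and $\widetilde A^t$.

\section{Existence of correctors in the plane}\label{plane}

Here $n=1$ and the hypotheses of Theorem \ref{main} hold. Let $\E_k$ be the conditional expectation on dyadic intervals of length $2^{-k}$, and let $D_k=\E_{k+1}-\E_k$. Let $\nu_s(f)(x)$ be the largest number of non-overlapping intervals of indices across which $\E_kf(x)$ changes by more than $s$. The jump form of L\'epingle's inequality (see \cite{L,JSW}) states that
\begin{equation}\label{lepingle}
\int_\R\nu_s(f)\,dx\leq Cs^{-2}\|f\|_2^2\qquad(s>0).
\end{equation}
For a function $h$ on $3Q=(x_0,x_1)$ we put
\[
T_Qh(x)=\frac1\ell\int_{x_0}^x\Big(h-\fint_{3Q}h\Big)\qquad(x\in3Q).
\]

\begin{lemma}\label{diagonal}
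Let $h$ be a complex Borel function on $\R^2_+$ with $|h|\leq1$ and $|h(x,s)-h(x,t)|\leq|A_1(x,s)-A_1(x,t)|$. Then
\[
\sum_{Q\subset R}\|T_Qh(\cdot,\tau_Q)\|_{L^2(3Q)}^2\leq C|R| .
\]
\end{lemma}

\begin{proof}
For $\ell(Q)=2^{-j}\leq\ell(R)$ put $h_j=1_{3R}\,h(\cdot,\tau_Q)$. We may restrict $j$ to a finite range. We claim that, uniformly in the integer $l$,
\begin{equation}\label{diag}
\sum_j\|D_{j+l}h_j\|_2^2\leq C|R| .
\end{equation}
By orthogonality and duality it suffices to bound $|\int\sum_jh_jD_{j+l}f|$ by $C|R|^{1/2}$ when $\|f\|_2=1$.

Fix $x\in3R$ and $m\geq0$. Define a sequence $h_j^m(x)$ which starts at the first value of $h_j(x)$, stays constant while it is within $2^{-m}$ of $h_j(x)$, and is reset to $h_j(x)$ otherwise. Each reset gives a jump of $A_1$, and alternate jumps are separated as in Definition \ref{jumps}. So there are at most $2J_{2^{-m}}(x,\tau_R)$ resets. With $h_j^{-1}=0$ we have $h_j=\sum_{m\geq0}(h_j^m-h_j^{m-1})$. The $m$th term is bounded by $3\cdot2^{-m}$, and it is constant on each of at most $k_m(x)=1+4J_{2^{-m}}(x,\tau_R)$ intervals of indices. On each interval the sum of $D_{j+l}f$ is an increment of the martingale. Thus, for any $\delta>0$,
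\[
\Big|\sum_j(h_j^m-h_j^{m-1})D_{j+l}f\Big|\leq3\cdot2^{-m}\Big(\delta k_m+\int_\delta^\infty\nu_s(f)\,ds\Big).
\]
Integrate over $3R$, use (\ref{lepingle}), and choose $\delta=(\int_{3R}k_m)^{-1/2}$. By (\ref{count}) the result is at most $C2^{-m}(1+\cN(2^{-m}))^{1/2}|R|^{1/2}$. This is summable in $m$ by (\ref{entropy}), which proves (\ref{diag}).

Next, for every $f\in L^2$,
\[
\sum_{\ell(Q)=2^{-j}}\|T_QD_kf\|_{L^2(3Q)}^2\leq C2^{-|j-k|}\|D_kf\|_2^2 .
\]
For $k\geq j$ this holds because $D_kf$ has mean zero on dyadic intervals of length $2^{-k}$. For $k<j$ it holds because $T_QD_kf=0$ unless $3Q$ contains a multiple of $2^{-k-1}$. Now write $h_j=\sum_lD_{j+l}h_j$, and apply Minkowski's inequality and (\ref{diag}).
\end{proof}

\begin{theorem}\label{corr1}
Each of $A$, $A^t$, $\widetilde A$ and $\widetilde A^t$ has correctors.
\end{theorem}

\begin{proof}
We first claim that, if $b$ is a smooth compactly supported function of a real number and a matrix, then $b_Q(x)=b(\phi'(x),A_\phi(x,\tau_Q))$ satisfies
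\begin{equation}\label{smoothfn}
\sum_{Q\subset R}\|T_Qb_Q\|^2_{L^2(3Q)}\leq C|R| .
\end{equation}
By Lemma \ref{freeze} we may replace $A_\phi(x,\tau_Q)$ by $M_Q(x)+z_Q$. By Fourier inversion, $b_Q$ then becomes
\[
\int\hat b(\xi,\Xi)\,e^{i\Xi\cdot z_Q}\,e^{i\xi\phi'(x)+i\Xi\cdot M_Q(x)}\,d\xi\,d\Xi .
\]
The first exponential is a constant of modulus one. Lemma \ref{diagonal} applies to $(1+|\Xi|)^{-1}e^{i\xi\phi'+i\Xi\cdot A_1}$, and $\hat b$ decays rapidly. So (\ref{smoothfn}) follows from Minkowski's inequality.

Let $B$ be one of the four matrices, and let $B_Q(x)=B(x,\tau_Q)=(b_{ij}(x))$. Define $\chi=\chi(x)$ on $3Q$ by
\[
\chi'=\frac{\kappa-(B_Qe)_1}{b_{11}},
\]
where the constant $\kappa$ is chosen so that $\chi$ can vanish at both endpoints. Both $\kappa$ and $\chi'$ are bounded. The field
\[
F^0=B_Q(e+\nabla\chi)=\big(\kappa,\ (B_Qe)_2+b_{21}\chi'\big)
\]
is independent of $t$ and has constant first component, so it is divergence free. Let $\bar F$ be its mean over $3Q$. Then $\chi=\ell\,T_Q\chi'$ and $F^0-\bar F=\ell\,\partial_xT_QF^0$. Now $\chi'$ and $F^0$ are linear combinations, with bounded constant coefficients, of functions $b_Q$ arising from finitely many fixed $b$. By (\ref{smoothfn}), $\ell^{-1}\av{\chi}_Q+\av{F^0-\bar F}_{-1,Q}$ is a Carleson sequence. Finally, $F=B(e+\nabla\chi)$ satisfies $\av{F-F^0}_Q\leq C(d_Q+o_Q)$, because $\chi'$ is bounded. Lemma \ref{freeze} now gives (\ref{corr}).
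\end{proof}

\section{Existence of correctors in higher dimensions}\label{higher}

Here $n\geq2$ and the hypotheses of Theorem \ref{main} hold. Fix a coordinate vector $e$. Functions on $\R^n$ are regarded as $t$-independent functions on $\R^{n+1}$.

We use the Kato square root theorem for systems \cite{AHMT}: if $\mathcal L$ is a second order divergence form system on $\R^n$ with bounded, complex, pointwise strongly elliptic coefficients, then $\|\mathcal L^{1/2}V\|_2\simeq\|\nabla V\|_2$. Applied to the adjoint, it shows that $\mathcal L^{-1/2}\dv$ is bounded on $L^2$. With the quadratic estimate for maximal accretive operators this gives
\begin{equation}\label{kato}
\sum_{s\in2^{\bf Z}}\|s(1+s^2\mathcal L)^{-1}\dv f\|_2^2\leq C\|f\|_2^2 .
\end{equation}
(The sum is comparable to the usual integral in $ds/s$ by the resolvent identity.)

Let $M(x)$ be a bounded, complex, strongly elliptic $(n+1)\times(n+1)$ matrix. Given $Q$, consider the following system on $\R^n$ for $V=(\chi,(\sigma_{ij}))$, where $1\leq i\leq n$ and $1\leq j\leq n+1$:
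\begin{equation}\label{system}
F^0=M(e+\nabla\chi),\qquad\ell^{-2}\chi=\dv F^0,\qquad(\ell^{-2}-\triangle)\sigma_{ij}=\kappa\,\partial_iF^0_j .
\end{equation}
If the constant $\kappa>0$ is small in terms of the ellipticity of $M$, this has the form $(\ell^{-2}+\mathcal L)V=\dv f$, where $\mathcal L$ is as above and $|f|\leq C$. Neither $\mathcal L$ nor $f$ depends on $Q$. By the Lax--Milgram Theorem there is a unique solution in the Sobolev space with weight $\varpi=\exp(-c\dist(x,Q)/\ell)$, for small $c$, and
\begin{equation}\label{weighted}
\int(\ell^{-2}|V|^2+|\nabla V|^2)\varpi\leq C\int|f|^2\varpi .
\end{equation}
The solution depends holomorphically on $M\in L^\infty$, since $\mathcal L$ and $f$ are affine in $M$. Let $\Theta_Q(M)\in L^2(3Q)$ be the restriction of $V/\ell$. Then
\begin{equation}\label{katocar}
\sum_{Q\subset R}\|\Theta_Q(M)\|_{L^2(3Q)}^2\leq C|R| .
\end{equation}
Indeed, (\ref{kato}) controls the contribution of $f1_{5R}$. By (\ref{weighted}), the rest contributes at most $C\sum_{Q\subset R}|Q|\exp(-c\ell(R)/\ell(Q))$.

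The unknown $\sigma$ is there to control the oscillation of the flux. Let $Y=(1-\ell^2\triangle)^{-1}F^0$. Then $\sigma_{ij}=\kappa\ell^2\partial_iY_j$ and $F_j^0=Y_j-\kappa^{-1}\sum_i\partial_i\sigma_{ij}$. With $\bar F=\fint_{3Q}Y$, Poincar\'e's inequality and (\ref{system}) give
\begin{equation}\label{frozen}
\ell^{-1}\av{\chi}_Q+\ell\av{\dv F^0}_{-1,Q}+\av{F^0-\bar F}_{-1,Q}\leq C|Q|^{-1/2}\|\Theta_Q(M)\|_{L^2(3Q)} .
\end{equation}
Also $\av{\nabla\chi}_Q\leq C$, by (\ref{weighted}).

Let $\cE$ be the compact convex set of real matrices which satisfy (\ref{ellipticity}) with constants $\lambda/2$ and $2\Lambda$, and let $\delta=\lambda/16$. For $M\colon\R^n\to\cE$ let $\Theta_Q[M]$ be the function
\[
z\mapsto\Theta_Q(P(M+z)P^t)\in L^2(3Q)
\]
of a constant complex matrix $z$. Let $\|\cdot\|$ denote the supremum norm over $|z|\leq\delta$.

\begin{lemma}\label{lipschitz}
For $M,M'\colon\R^n\to\cE$ we have $\sum_{Q\subset R}\|\Theta_Q[M]\|^2\leq C|R|$ and
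\[
\sum_{Q\subset R}\|\Theta_Q[M]-\Theta_Q[M']\|^2\leq C\|M-M'\|_\infty^2|R| .
\]
\end{lemma}

\begin{proof}
For a holomorphic function, the square of the supremum over $|z|\leq\delta$ is at most $C$ times the mean square over $|z|<2\delta$. So it suffices to prove both estimates for a fixed $z$ with $|z|<2\delta$. The first is (\ref{katocar}), and it implies the second if $\|M-M'\|_\infty\geq\delta$. Otherwise, (\ref{katocar}) holds uniformly for the matrices $P(M+\zeta(M'-M)+z)P^t$ with $|\zeta|<\delta/\|M-M'\|_\infty$. The Schwarz Lemma in $\zeta$, for functions with values in $\bigoplus_QL^2(3Q)$, gives the second estimate.
\end{proof}

\begin{lemma}\label{chain}
Let $B\colon\R^{n+1}_+\to\cE$ be Borel, with $|B(x,s)-B(x,t)|\leq|A_1(x,s)-A_1(x,t)|$, and put $B_Q=B(\cdot,\tau_Q)$. Then
\[
\theta_Q(B)=|Q|^{-1/2}\inf\big\{\|\Theta_Q[M]\|\ :\ M\colon\R^n\to\cE,\ M=B_Q\text{ on }3Q\big\}
\]
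is a Carleson sequence.
\end{lemma}

\begin{proof}
Fix $R$. We define families $\{R\}=\cF_{-1}\subset\cF_0\subset\cF_1\subset\cdots$ of subcubes of $R$. Given $\cF_{m-1}$, we work downwards from $R$. A cube $Q$ is put in $\cF_m$ if it belongs to $\cF_{m-1}$, or if
\[
\sup_{3Q}|B_Q-B_S|>2^{-m},
\]
where $S$ is the smallest member of $\cF_m$ strictly containing $Q$. In the second case each $x\in Q$ sees a jump of $A_1$ between the heights $\tau_Q$ and $\tau_S$, at a point $y$ with $|y-x|<\tau_Q$. For fixed $x$ these intervals of heights do not overlap, and alternate ones are separated. So at most $2J_{2^{-m}}(x,\tau_R)$ cubes of $\cF_m\setminus\cF_{m-1}$ contain $x$. By (\ref{count}),
\begin{equation}\label{packing}
\sum_{S\in\cF_m}|S|\leq C\Big(1+\sum_{i=0}^m\cN(2^{-i})\Big)|R| .
\end{equation}

For $Q\subset R$ let $Q_m$ be the smallest member of $\cF_m$ containing $Q$. For $m\geq0$ we have $Q_m\subset Q_{m-1}$ and $|B_Q-B_{Q_m}|\leq2^{-m}$ on $3Q$. Put $M^{Q,-1}=B_R$. Let $M^{Q,m}$ equal $B_{Q_m}$ on $3Q_m$ and $M^{Q,m-1}$ elsewhere. Since $(Q_m)_i=Q_i$ for $i\leq m$, the pair $M^{Q,m},M^{Q,m-1}$ depends on $Q$ only through $Q_m$, and
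\[
\|M^{Q,m}-M^{Q,m-1}\|_{L^\infty(\R^n)}\leq C2^{-m}.
\]
So $M^{Q,m}$ converges uniformly to an $\cE$-valued function $M^Q$, which equals $B_Q$ on $3Q$.

For each $S\in\cF_m$, apply Lemma \ref{lipschitz} in $S$ to the cubes $Q$ with $Q_m=S$. By Minkowski's inequality and (\ref{packing}),
\begin{align*}
\Big(\sum_{Q\subset R}\|\Theta_Q[M^Q]\|^2\Big)^{1/2}&\leq C|R|^{1/2}+C\sum_{m\geq0}2^{-m}\Big(\sum_{S\in\cF_m}|S|\Big)^{1/2}\\
&\leq C|R|^{1/2}\Big(1+\sum_{i\geq0}2^{-i}\sqrt{\cN(2^{-i})}\Big).
\end{align*}
The last sum is finite by (\ref{entropy}).
\end{proof}

\begin{theorem}\label{corr2}
Both $A$ and $A^t$ have correctors.
\end{theorem}

\begin{proof}
The hypotheses are invariant under transposition, so we consider only $A$. Choose finitely many real matrices $z^i$ such that every value of $A_2$ is within $\delta$ of one of them. Let $\Pi$ be the nearest point projection onto $\cE$. It has Lipschitz constant one, so Lemma \ref{chain} applies to each $B^i=\Pi(A_1+z^i)$. Hence
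\[
\beta_Q=d_Q+o_Q+\sum_i\theta_Q(B^i)+\min(\ell,1/\ell)
\]
is a Carleson sequence. We verify (\ref{corr}) with $C\beta_Q$ on the right.

If $o_Q>\delta$, take $\chi=0$ and $\bar F=0$. Otherwise choose $i$ so that $z=z_Q-z^i$ has $|z|\leq\delta$. On $3Q$ the matrix $M_Q+z^i$ is within $2\delta$ of $A_\phi(\cdot,\tau_Q)$, so it lies in $\cE$ and equals $B^i_Q$. Choose an $\cE$-valued $M$ which agrees with it on $3Q$ and has $\|\Theta_Q[M]\|\leq\beta_Q|Q|^{1/2}$. Let $\chi$ and $F^0$ solve (\ref{system}) for the real matrix $P(M+z)P^t$. On $W_Q$ this matrix equals $P(M_Q+z_Q)P^t$, which is uniformly within $C(d_Q+o_Q)$ of $A$. Thus $F=A(e+\nabla\chi)$ satisfies $\av{F-F^0}_Q\leq C\beta_Q$, and (\ref{frozen}) gives (\ref{corr}).
\end{proof}

Theorem \ref{main} follows from Theorems \ref{abstract}, \ref{corr1} and \ref{corr2}, together with (\ref{conj}).

\appendix
\section*{Appendix: An Example}

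We prove Theorem \ref{sharp}. As in \cite{CFK}, the operator is a pull-back of the Laplacian. We build a positive martingale with a singular limit, and realise each of its steps at its own scale. Assume for now that $n=1$.

\medskip
\emph{The martingale.} Define integers $N_m\geq0$, for $m\geq3$, by
\[
N_3+\dots+N_m=\big\lfloor\min\{4^m,\tfrac14\cN(24\cdot2^{-m})\}\big\rfloor .
\]
Then $2^{-m}\sqrt{N_m}\leq1$ and
\[
2\sum_m2^{-m}\sqrt{N_m}\geq\sum_m2^{-m}\sqrt{N_3+\dots+N_m}=\infty .
\]
So we can divide the $m$ with $N_m\geq1$ into consecutive finite groups $G_1,G_2,\dots$ with $1\leq\sum_{m\in G_l}2^{-m}\sqrt{N_m}\leq2$. Divide the positive integers into consecutive intervals $I_1,I_2,\dots$ of lengths $L_l=\prod_{m\in G_l}N_m$. For each $m\in G_l$, cut $I_l$ into $N_m$ consecutive blocks of equal length, and let $b(m,j)$ be the block containing $j$.

Let $\theta_1,\theta_2,\dots$ be independent and uniformly distributed on $\R/2\pi{\bf Z}$. Here $\E_j$ denotes conditioning on $\theta_1,\dots,\theta_j$, and $D_j=\E_j-\E_{j-1}$. For $j\in I_l$ put
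\[
a_j=1+\sum_{m\in G_l}2^{-m}g_{b(m,j)},\qquad g_b=\sin\Big(|b|^{-1/2}\sum_{i\in b}\cos\theta_i\Big).
\]
Then $|a_j-1|\leq1/4$. For $j\in b$ and $s=|b|^{-1/2}$ we have $|D_jg_b|\leq2s$ and
\[
\E(g_b\cos\theta_j)=\E\big(\cos\theta_1\sin(s\cos\theta_1)\big)\,\big(\E\cos(s\cos\theta_1)\big)^{|b|-1}\geq cs .
\]
So the martingale differences $\alpha_j=D_ja_j/\E_{j-1}a_j$ satisfy
\[
|\alpha_j|\leq\min\{2/3,CL_l^{-1/2}\},\qquad\E\alpha_j^2\geq c/L_l .
\]
The product $K_l=\prod_{j\in I_l}(1+\alpha_j)$ depends only on the $\theta_j$ with $j\in I_l$. The bounds above give $\E K_l=1$, $\E\log K_l\leq-c$ and $\E K_l^{-1}\leq C$. Therefore
\[
c\leq2\E\big(K_l^{-1/2}(1-K_l^{1/2})\big)\leq C\big(2-2\E K_l^{1/2}\big)^{1/2},
\]
and $\E K_l^{1/2}\leq1-c_0$ for a constant $c_0>0$. Set $k_0=1$ and
\[
k_j=\prod_{i\leq j}(1+\alpha_i),\qquad w_j=\frac{k_{j-1}}{\E_{j-1}a_j},\qquad p_j=a_jw_j .
\]
Each is a positive real-analytic function of finitely many $\theta_i$. The function $w_j$ depends only on $\theta_1,\dots,\theta_{j-1}$, and $w_{j+1}\simeq w_j\geq c3^{-j}$. Moreover $\E_jp_j=\E_jp_{j+1}=k_j$. At the last index $j(l)$ of $I_l$ we have $p_{j(l)}=k_{j(l)}$.

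\medskip
\emph{The scales.} We substitute $\theta_i=q_ix$, with positive integers $q_i$, and regard all these as functions of $x$. If $H$ is a smooth function of $\theta_1,\dots,\theta_i$ with $\E_{i-1}H=0$, an integration by parts shows that $\int_0^xH\to0$ uniformly on $[0,2\pi]$ as $q_i\to\infty$ with $q_1,\dots,q_{i-1}$ fixed.

Let $\delta_j=\delta10^{-j}$, with $\delta$ small. We choose $q_1,t_1,q_2,t_2,\dots$ in this order. For $i\in I_l$, take $q_i$ so large that on $[0,2\pi]$
\[
\Big|\int_0^xD_i(p_{j+1}-p_j)\Big|\leq2^{-i}\delta_jt_j\quad(1\leq j<i),\qquad\Big|\int_0^xD_i\big(k_{j(l)}^{1/2}\big)\Big|\leq2^{-i}.
\]
Then take $0<t_i\leq\min\{1,t_{i-1}/8\}$, where $t_0=\infty$, with two further properties. First, $t_i\|w_{i+1}\|_{C^i(\R)}\leq\delta_i$. Second, the set $Y_i=\{x\in[0,2\pi]\,|\,k_i(x)\leq1\}$ has at most $1/t_i$ components; it has finitely many by analyticity.

Let $c_j$ be the mean of $p_j$ over $[0,2\pi]$, and let $h_j(x)=c_j^{-1}\int_0^xp_j$. Since $p_{j+1}-p_j=\sum_{i>j}D_i(p_{j+1}-p_j)$, we have $|c_{j+1}-c_j|\leq\delta_jt_j$, and so $1/2\leq c_j\leq2$. As $h_j(x)-x$ is periodic, we also have $\|h_{j+1}-h_j\|_{L^\infty(\R)}\leq C\delta_jt_j$. Thus $h_j$ converges to a continuous non-decreasing function $h$, with $\|h-h_j\|_\infty\leq C\delta_jt_j$.

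The second condition on the $q_i$ gives
\[
\int_0^{2\pi}k_{j(l)}^{1/2}\leq(1-c_0)\int_0^{2\pi}k_{j(l-1)}^{1/2}+2^{-j(l-1)},
\]
so these integrals tend to zero. Along $j=j(l)$ we therefore have
\[
|[0,2\pi]\setminus Y_j|\leq\int_0^{2\pi}k_j^{1/2}\to0,\qquad\int_{Y_j}dh\leq2\int_0^{2\pi}k_j^{1/2}+C\delta_j\to0 .
\]
Hence $dh$ is singular.

\medskip
\emph{The operator.} Take a smooth partition of unity $\zeta_j\geq0$ on $(0,\infty)$, with $\zeta_j$ supported in $[t_j,2t_{j-1}]$, equal to one on $[2t_j,t_{j-1}]$, and satisfying $t|\zeta_j'|+t^2|\zeta_j''|\leq C$. Define $\Phi=(\Phi_1,\Phi_2)$ by
\[
\Phi_1(x,t)=\sum_j\zeta_j(t)h_j(x),\qquad\Phi_2(x,t)=\sum_j\frac{w_j(x)}{c_j}\int_0^t\zeta_j .
\]
This map is smooth in $\R^2_+$. With $w=\sum\zeta_jw_j/c_j$, write
\[
D\Phi=w\begin{pmatrix}a&\eps_1\\ \eps_2&1\end{pmatrix}.
\]
Then $a=a_j$ for $2t_j\leq t\leq t_{j-1}$. On the zone $Z_j=[t_j,2t_j]$, $a$ is a convex combination of $a_j$ and $a_{j+1}$, and $|\partial_ta|\leq C|a_{j+1}-a_j|/t_j$. For $t_j\leq t\leq t_{j-1}$,
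\[
\partial_t\Phi_1=\zeta_j'\,(h_j-h_{j+1}),\qquad\partial_x\Phi_2=\sum_{i\geq j}\frac{w_i'}{c_i}\int_0^t\zeta_i ,
\]
where $w_1'=0$. Regarded as paths in $L^\infty(\R)$ on this interval, both have size and total variation at most $C\delta_j$. For $\eps_1$ and $\eps_2$ the corresponding bound is $C3^j\delta_j$. So, if $\delta$ is small,
\[
A=\det D\Phi\,(D\Phi^t\,D\Phi)^{-1}=\diag(1/a,a)+E,\qquad\int_0^\infty\|\partial_tE\|_\infty\,dt\leq\tfrac12 ,
\]
and $A$ is smooth, symmetric and uniformly elliptic, with determinant one.

The field $A\nabla\Phi_2=(-\partial_t\Phi_1,\partial_x\Phi_1)$ is divergence free, and $\Phi_2$ is positive and vanishes continuously on the boundary. So $U=\Phi_2$ in Lemma \ref{green}. By (\ref{riesz}), $\omega$ is the weak limit of $\partial_x\Phi_1(x,t)\,dx$ as $t\to0$, which is $dh$. Thus the elliptic measure is singular and every $(D)_p$ fails. Every $(R)_p$ fails too, since $(R)_p^A$ implies $(D)_{p'}^{A^t}$ \cite{KP1}. As $\widetilde A=A$, every $(N)_p$ fails by (\ref{conj}).

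\medskip
\emph{The jumps.} We count separated intervals $[s,t]$ with $\|A(\cdot,s)-A(\cdot,t)\|_\infty>\eps$. At most $1/\eps$ of them carry a change in $E$ larger than $\eps/2$. On the others $\|a(\cdot,s)-a(\cdot,t)\|_\infty>\eps/6$.

Define the level of $Z_j$ to be the least $m$ for which the terms with coefficient $2^{-m}$ in $a_j$ and $a_{j+1}$ differ. A missing term counts as zero, and the level is infinite if no terms differ. There are at most $2N_m$ zones of level $m$. If $[s,t]$ meets no zone of level at most $m$, then $\|a(\cdot,s)-a(\cdot,t)\|_\infty\leq2^{1-m}$. Choose $m$ with $12\cdot2^{-m}\leq\eps<24\cdot2^{-m}$. Then each remaining interval meets a zone of level at most $m$, and a zone meets at most two separated intervals. So the number of remaining intervals is at most
\[
4\sum_{3\leq i\leq m}N_i\leq\cN(24\cdot2^{-m})\leq\cN(\eps).
\]
This proves $J_\eps\leq\cN(\eps)+1/\eps$.

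Now take $\cN(\eps)=\eps^{-2}\log^{-2}(2+1/\eps)$, and consider $\sum\|A(\cdot,s)-A(\cdot,t)\|_\infty^2$ over any non-overlapping intervals $[s,t]$. Those with $t>2s$ form two separated families, so they contribute at most $C\int_0^C\eps(\cN(\eps)+1/\eps)\,d\eps<\infty$. Each of the others meets at most one zone, and $a$ has variation at most $C2^{-m}$ on a zone of level $m$. So these contribute at most $C+C\sum4^{-m}N_m\leq C+C\sum m^{-2}$. Thus the $2$-variation is finite.

For $n\geq2$, let $A$ act as above in the variables $(x_1,t)$ and as the identity in $x_2,\dots,x_n$. The function $U$ is unchanged, so $\omega=dh(x_1)\,dx_2\cdots dx_n$ is singular. The jumps were counted in the norm of $L^\infty$, so the same bounds hold. This completes the proof of Theorem \ref{sharp}. \qed

\end{document}
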